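\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\par\smallskip\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}
\numberwithin{equation}{section}
\newcommand{\sk}[1]{\left\langle #1 \right\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE Instability of the Bethe solution of the\\[1mm]
$H^{2|2}$ model in every dimension}\\[3mm]
{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
The $M$-layer lattices over $\Z^d$ are $d$-dimensional graphs used to expand
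around the Bethe lattice in powers of $1/M$. For the Anderson transition,
this expansion has been predicted to break down in every dimension. We prove
the breakdown for the $H^{2|2}$ model and the vertex-reinforced jump process.
On every $M$-layer lattice, exponential localization persists up to distance
$c(\log M)^{-2}$ beyond the critical point of the Bethe lattice. If $d\ge3$
and the girth is at least of order $\log M$, the process is transient from
distance $C(\log M)^{-2}$ on. In this case the critical point is therefore
shifted by an amount of exact order $(\log M)^{-2}$, whatever the
dimension.\\[1mm]
{\footnotesize Key words: hyperbolic sigma model, vertex-reinforced jump
process, Bethe lattice, upper critical dimension, Brunet--Derrida shift.}
\end{abstract}

\section{Introduction}

In \cite{PW}, Poudevigne-Auboiron and Wildemann showed that the
vertex-reinforced jump process (VRJP) on a regular tree has a transition of
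infinite order. At distance $\eps$ above the critical weight $W_*$, the
expected time spent at the starting point is $\exp(\Theta(\eps^{-1/2}))$. By
the work of Sabot and Tarr\`es \cite{ST}, the VRJP is equivalent to the
$H^{2|2}$ model, which Zirnbauer \cite{Z} introduced as a model for the
Anderson transition. On $\Z^d$, $d\ge3$, it is localized for small weights
\cite{DS} and delocalized for large weights \cite{DSZ}, and there is a single
transition from recurrence to transience \cite{P}.

Whether the behavior on the tree describes any finite dimension is an old
question. Mirlin and Fyodorov \cite{MF} argued that it does not, so that the
upper critical dimension of the Anderson transition is infinite. The
$M$-layer construction \cite{AAL} gives a quantitative form of the question.
One takes $M$ copies of $\Z^d$ and rewires the $M$ copies of each edge by a
permutation. The resulting graph is $d$-dimensional at large scales and, for
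typical permutations, looks like a tree at small scales. For a model above
its upper critical dimension, one expects the Bethe solution to be correct up
to a shift of the critical point of order $1/M$. For the Anderson model,
Baroni, Garcia Lorenzana, Rizzo, and Tarzia \cite{BGRT} evaluated the first
correction numerically. In every dimension they found it to be of size
$M^{-1}\exp(\mathrm{const}/\sqrt\eps)$, up to powers of $\eps$, and they
concluded that the Bethe solution is always unstable. Their correction
reaches order one when $\eps$ is of order $(\log M)^{-2}$. This is also the
scale of the velocity shift found by Brunet and Derrida \cite{BD} for fronts
with a cutoff.

In this paper, we prove the instability for the $H^{2|2}$ model and identify
its scale; see Theorem \ref{th:main}. On every $M$-layer lattice, the
critical weight exceeds $W_*$ by at least $c(\log M)^{-2}$. In particular,
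there is no dimension in which it has an expansion around $W_*$ in powers of
$1/M$. For lattices of logarithmic girth, we prove a matching upper bound,
and we show that the essential singularity of the tree is valid down to this
scale. To our knowledge, neither side was accessible before: the localization
criteria of \cite{DS,CZ} apply only below the threshold of the tree, while
the delocalization proof of \cite{DSZ} needs very large weights.

We do not obtain critical exponents at fixed $M$, nor the constant in front
of $(\log M)^{-2}$. The lower bound covers all rewirings, including
independent uniform ones. The upper bound uses the girth assumption.

\paragraph{Overview of this article.}
Section \ref{se:results} contains the definitions and the results.

In Section \ref{se:tools}, we collect known properties of the random
Schr\"odinger operator associated with the VRJP. We then combine local
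scaling \cite{DMR} with the monotonicity theorem of \cite{P} to prove a
correlation inequality, which turns a bound on the mean Green's function into
bounds on negative moments of high order.

Localization is proved in Section \ref{se:loc}, by a recursion along
self-avoiding paths with an oscillating test function.

In Section \ref{se:criterion}, we show that a small killing rate can be
removed at little cost. This gives a criterion for transience. In Section
\ref{se:tree}, we verify the criterion by comparing the killed process with
the process on the tree, and we complete the proof of the main theorem.

\section{Definitions and main results}\label{se:results}

\subsection{The process and its Schr\"odinger operator}

Let $\G$ be an infinite connected simple graph with degrees at most $b+1$,
where $b\ge2$. We write $B(x,n)$ for the closed ball of radius $n$ around $x$.
Given $W>0$, the VRJP $(Y_t)_{t\ge0}$ jumps to a neighbor $y$ of its current
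position at rate $W(1+\ell_y(t))$, where $\ell_y(t)$ is the time spent at $y$
up to time $t$. For $h\ge0$, we set
\begin{align}\label{eq:Gbar}
\bar G_h(x,y)=\int_0^\infty e^{-ht}\,\PP_x(Y_t=y)\,dt,\qquad
T(x)=\bar G_0(x,x).
\end{align}
Let $W_c(\G)$ be the supremum of all $W$ for which the VRJP is almost surely
recurrent. The critical weight $W_*=W_*(b)$ of the $(b+1)$-regular tree $\T$
is the solution of $bI(W_*)=1$, where
\begin{align}\label{eq:I}
I(W)=\sqrt{\frac{W}{2\pi}}\int_\R e^{-W(\cosh\xi-1)}\,d\xi
=\int_\R\frac{e^{-z^2/2}}{\sqrt{1+z^2/(4W)}}\,\frac{dz}{\sqrt{2\pi}};
\end{align}
see \cite{BS}. The second expression shows that $I$ is smooth and strictly
increasing.

Let $V$ be a finite set, $\W$ a symmetric matrix on $V$ with nonnegative
entries and zero diagonal, and $\eta\in[0,\infty)^V$. For $\beta\in\R^V$, put
$H=\operatorname{diag}(\beta)-\W$, $G=H^{-1}$, and $\psi=G\eta$. Then
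\begin{align}\label{eq:nu}
\nu^{\W,\eta}(d\beta)=1_{\{H>0\}}
\frac{e^{-\frac12\sk{1,H1}-\frac12\sk{\eta,G\eta}+\sk{\eta,1}}}
{(2\pi)^{|V|/2}\sqrt{\det H}}\,d\beta
\end{align}
is a probability measure, and its Laplace transform is
\begin{align}\label{eq:laplace}
\E\big[e^{-\frac12\sk{\lambda,\beta}}\big]
=e^{-\sk{\eta,\theta-1}-\sum_{\{i,j\}}\W_{ij}(\theta_i\theta_j-1)}
\prod_{i\in V}\theta_i^{-1},\qquad\theta_i=\sqrt{1+\lambda_i},
\end{align}
for $\lambda\in(-1,\infty)^V$; see \cite{STZ,SZ,LW,DMR}.

For a finite set $V$ of vertices of $\G$, we take $\W_{ij}=W1_{\{i\sim j\}}$
and $\eta^V_i=W|\{j\notin V:j\sim i\}|$. Sabot and Zeng \cite{SZ} showed that
the measures $\nu^{\W,\eta^V}$ are the marginals of a single random field
$\beta$ on $\G$. We denote the corresponding objects by $G_V$ and
$\psi_V=G_V\eta^V$. The field $\log\psi_V$ is the horospherical field of the
$H^{2|2}$ model with wired boundary conditions. By \cite[Theorem 1]{SZ},
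$\psi_V(x)$ is a martingale along an exhaustion of $\G$, and the VRJP is
almost surely recurrent if its limit vanishes almost surely for every $x$.

\subsection{$M$-layer lattices}

An \emph{$M$-layer lattice} over $\Z^d$ has vertex set
$\Z^d\times\{1,\ldots,M\}$. For every edge $\{z,z'\}$ of $\Z^d$, it contains
a perfect matching between the $M$ vertices over $z$ and the $M$ vertices
over $z'$, and it has no other edges. It is regular of degree $b+1=2d$ and
satisfies
\begin{align}\label{eq:volume}
|B(x,n)|\le M(2n+1)^d.
\end{align}
If it is disconnected, all statements refer to each of its components.

\begin{theorem}[Shift of the critical point]\label{th:main}
Let $d\ge3$, and let $\G$ be an $M$-layer lattice over $\Z^d$.
\begin{enumerate}
\item[(a)] There are $c,C,M_0>0$, depending only on $d$, such that for
$M\ge M_0$ and $W\le W_*+c(\log M)^{-2}$, the VRJP is almost surely recurrent
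and
\begin{align}
\E\big[G_V(x,y)^{1/3}\big]\le Ce^{-c\dist(x,y)/(\log M)^3}
\quad\text{for all finite $V$ and $x,y\in V$.}
\end{align}
\item[(b)] For $a>0$, there are $c,C,M_0>0$, depending only on $d$ and $a$,
with the following property. If $M\ge M_0$ and $\G$ has girth at least
$a\log M$, then the VRJP is almost surely transient whenever
$\eps=W-W_*\ge C(\log M)^{-2}$. If in addition $\eps\le c$, then
\begin{align}\label{eq:bethe-law}
e^{c/\sqrt\eps}\le T(x)\le e^{C/\sqrt\eps}\quad\text{for all }x.
\end{align}
\end{enumerate}
In particular, under the assumptions of (b),
\begin{align}
\frac{c}{(\log M)^2}\le W_c(\G)-W_*\le\frac{C}{(\log M)^2}.
\end{align}
\end{theorem}

\paragraph{Remark.}
Lattices as in (b) exist for some $a=a(d)>0$ and arbitrarily large $M$.
Indeed, by \cite{ES} there are $2d$-regular graphs on $M$ vertices with girth
at least $a\log M$. By Petersen's theorem, such a graph is a union of $d$
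two-factors. Orienting them gives $d$ permutations, and we use the $i$-th
permutation on all edges of $\Z^d$ in direction $i$. The resulting periodic
lattice covers the finite graph, so its girth is at least as large.

\medskip
Part (a) is a consequence of the following result for general graphs.

\begin{theorem}[Localization beyond $W_*$]\label{th:loc}
There are $c_1,C_1,L_1>0$, depending only on $b$, such that the following
holds for every $\G$ with degrees at most $b+1$. Let $L\ge L_1$,
$W\le W_*+c_1L^{-2}$, and $n=\lceil C_1L^3\rceil$. Then $T(x)\ge e^{2L/3}$
for all $x$. If moreover $|B(x,n+1)|\le e^{L/10}$ for all $x$, then the VRJP
is almost surely recurrent, and with a universal constant $\kappa$,
\begin{align}\label{eq:decay}
\E\big[G_V(x,z)^{1/3}\big]\le\kappa\,2^{-\lfloor\dist(x,z)/(n+2)\rfloor}
\quad\text{for all finite $V$ and $x,z\in V$.}
\end{align}
\end{theorem}

Part (b) rests on a criterion which involves only the process killed at a
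positive rate.

\begin{theorem}[Criterion for transience]\label{th:criterion}
Let $d\ge3$, and let $p\ge12(d+2)$ be an integer. There is $K=K(d,p)>1$ with
the following property. Let $\G$ be an $M$-layer lattice over $\Z^d$ and
$W\in[W_*,W_*+1]$. Assume that an integer $r\ge1$ and $h_0\in(0,1]$ satisfy
\begin{align}\label{eq:cond1}
K^rM^{22/p}h_0^{1/8}\le1,
\end{align}
and that for every $x$ there is a probability vector $X_x$ on $B(x,r)$ with
\begin{align}\label{eq:cond2}
\sk{X_x,\bar G_{h_0}X_x}\le\frac1{64p}.
\end{align}
Then $T(x)\le\bar G_{h_0}(x,x)+1$ for all $x$, and the VRJP is almost surely
transient.
\end{theorem}

\section{Some tools}\label{se:tools}

\subsection{Known properties}

On $\{H>0\}$, one has the expansion over paths in $V$
\begin{align}\label{eq:paths}
G(i,j)=\sum_{n\ge0}\ \sum_{i=x_0,\ldots,x_n=j}\
\prod_{k=1}^n\W_{x_{k-1}x_k}\prod_{k=0}^n\beta_{x_k}^{-1}.
\end{align}
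For $U\subseteq V$, let $G_U$ be the inverse of the restriction of $H$ to $U$.
By \eqref{eq:paths}, its entries are nonnegative, increasing in $U$, and
decreasing in $\beta$.

Let $\tau_\zeta$ be the hitting time of level $1$ by a Brownian motion with
drift $\zeta\ge0$ started at $0$. It is stochastically decreasing in $\zeta$,
and $\kappa:=\E[\tau_0^{1/3}]<\infty$. For $\zeta>0$, one has
$\E[\tau_\zeta]=1/\zeta$, and $\log(\zeta\tau_\zeta)$ has the density
\begin{align}\label{eq:ig}
\sqrt{\zeta/(2\pi)}\;e^{-\xi/2-\zeta(\cosh\xi-1)},\qquad\xi\in\R.
\end{align}
The moments of the inverse Gaussian variable $\zeta\tau_\zeta$ are
\begin{align}\label{eq:Pk}
P_k(\zeta):=\E\big[(\zeta\tau_\zeta)^{k+1}\big]
=\sum_{j=0}^k\frac{(k+j)!}{j!\,(k-j)!}\,(2\zeta)^{-j}\ \ge\ \zeta^{-k}.
\end{align}

Throughout, every vertex of $V$ is joined to the support of $\eta$ by a path
with positive weights. The measure $\nu^{\W,\eta}$ then has the following
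properties.

\begin{enumerate}
\item[(P1)] \emph{Marginals.} The restriction $\beta_U$ has a law of the same
form, with $\eta_i$ replaced by $\eta_i+\sum_{j\in V\setminus U}\W_{ij}$.
Restrictions to disjoint sets not joined by a positive weight are independent.
\item[(P2)] \emph{One vertex} \cite{SZ,LW}. Given $(\beta_y)_{y\ne x}$, the
variable $G(x,x)$ has the law of $\tau_\zeta$, where
\begin{align}\label{eq:zeta}
\zeta=\eta_x+\sum_{y\ne x}\W_{xy}(G_{V\setminus\{x\}}\eta)(y).
\end{align}
Moreover, $\psi_x=\zeta G(x,x)$. Hence, by \eqref{eq:ig} and \eqref{eq:Pk},
\begin{align}\label{eq:ward}
\E[\psi_x]=1,\quad\E[\psi_x^{-p}]=\E[\psi_x^{p+1}],\quad
\E[G(x,x)]=\E[\zeta^{-1}]=\E[\psi_x^2]-1.
\end{align}
\item[(P3)] \emph{Monotonicity} \cite{P}. For convex $f$, the expectation
$\E[f(\psi_x)]$ does not increase when entries of $\W$ or $\eta$ are
increased.
\item[(P4)] \emph{Local scaling} \cite[Theorem 3.1]{DMR}. Let
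$\theta=\sqrt{1+\lambda}$, viewed as a diagonal matrix. Under the probability
measure proportional to $e^{-\frac12\sk{\lambda,\beta}}\nu^{\W,\eta}(d\beta)$,
the matrix $\theta H\theta$ has the law of $H$ under
$\nu^{\theta\W\theta,\theta\eta}$.
\item[(P5)] \emph{Additivity.} For $\eta'\ge0$, the measure
$\nu^{\W,\eta+\eta'}$ is the law of $\beta+D$, where
$\beta\sim\nu^{\W,\eta}$ and $D\ge0$ is independent of $\beta$ with
$\E[D]=\eta'$.
\end{enumerate}
Properties (P1), (P4), and (P5) can be read off from \eqref{eq:laplace}. In
(P5), the $D_i$ are independent inverse Gaussian variables with
$\E[e^{-\lambda D_i/2}]=e^{-\eta'_i(\sqrt{1+\lambda}-1)}$. By
\eqref{eq:laplace}, each $\beta_i$ has all moments. Keeping a single path in
\eqref{eq:paths}, we see that $\zeta^{-1}$ has all moments, and so does
$\psi_x$.

For a finite set $V$ of vertices of $\G$ and $h\ge0$, let $\bar G_{V,h}$ be
the expectation of $G$ under $\nu^{\W,\eta^V+h}$. The isomorphism theorem of
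Bauerschmidt, Helmuth, and Swan \cite{BHS} takes the form
\begin{align}\label{eq:bhs}
\bar G_{V,h}(x,y)=\int_0^\infty e^{-ht}\,
\PP_x(Y_t=y,\ Y_s\in V\text{ for all }s\le t)\,dt.
\end{align}
To check it, write $\beta_{x_k}^{-1}=\int_0^\infty e^{-s_k\beta_{x_k}}ds_k$
in \eqref{eq:paths} and apply \eqref{eq:laplace}. Then substitute
$2s_k=(1+l_k+t_k)^2-(1+l_k)^2$, where $l_k$ is the sum of all $t_j$ with
$j<k$ and $x_j=x_k$. The integrand becomes the density of the trajectory with
holding times $t_k$ for the VRJP on $V$, killed at rate $\eta^V+h$.

By \eqref{eq:bhs}, $\bar G_{V,h}$ increases to $\bar G_h$ as $V$ exhausts
$\G$. Thus $\bar G_h$ is symmetric and positive semidefinite whenever its
diagonal is finite. By \eqref{eq:ward} and (P3), $T(x)$ does not increase
when $W$ is increased or edges are added.

\begin{lemma}\label{le:transient}
If $T(y)<\infty$ for all $y$, then the VRJP is almost surely transient.
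\end{lemma}
\begin{proof}
Since $\bar G_0(x,y)^2\le T(x)T(y)$, all total local times $\ell_y(\infty)$
are finite. The compensator of the number of jumps from $y$ to $z$ is at most
$W\ell_y(\infty)(1+\ell_z(\infty))<\infty$. Hence every edge is crossed
finitely often.
\end{proof}

\subsection{A correlation inequality}

In this subsection, the graph of positive weights on $V$ is connected, and
$k\ge1$ is an integer.

\begin{lemma}[Correlation inequality]\label{le:correlation}
Let $\eta=\eta^1+\eta^2$ with nonzero $\eta^1,\eta^2\ge0$, and let
$w=\sk{\eta^1,G\eta^2}$. Under $\nu^{\W,\eta}$, one has
\begin{align}\label{eq:correlation}
\E[wP_k(w)]\ge(\E[w]-k)\,\E[P_k(w)].
\end{align}
\end{lemma}
\begin{proof}
Set $\Pi=\Pi(\W,\eta^1,\eta^2)=\E[P_k(w)]$. Add a vertex $o$, joined to $V$
by the weights $\eta^1$, and consider the model on $V\cup\{o\}$ with boundary
vector $\eta^2$, extended by $0$ at $o$. By (P1), its marginal on $V$ is
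$\nu^{\W,\eta}$. The quantity \eqref{eq:zeta} at $o$ equals $w$. Therefore
$\Pi=\E[\psi_o^{k+1}]<\infty$, and by (P3), $\Pi$ is nonincreasing in each of
its three arguments.

Let $\lambda\ge0$ and $\theta=\sqrt{1+\lambda}$. Since
$w=\sk{\theta\eta^1,(\theta H\theta)^{-1}\theta\eta^2}$, property (P4) gives
\begin{align}
\E\big[e^{-\frac12\sk{\lambda,\beta}}P_k(w)\big]
=\E\big[e^{-\frac12\sk{\lambda,\beta}}\big]\,
\Pi(\theta\W\theta,\theta\eta^1,\theta\eta^2)
\le\E\big[e^{-\frac12\sk{\lambda,\beta}}\big]\,\Pi.
\end{align}
By \eqref{eq:paths}, $G(i,j)$ is an integral of
$e^{-\frac12\sk{\lambda,\beta}}$ with respect to a positive measure on
$\{\lambda\ge0\}$. Consequently,
\begin{align}\label{eq:negcorr}
\E[G(i,j)P_k(w)]\le\E[G(i,j)]\,\Pi\quad\text{for all }i,j\in V.
\end{align}

Next, let $Q=\frac12\sk{\eta,G\eta}$ and $s>0$. By \eqref{eq:nu}, tilting by
$e^{-sQ}$ replaces $\eta$ by $\sqrt{1+s}\,\eta$. Using
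$P_k(w)\le(1+s)^kP_k((1+s)w)$, we obtain
\begin{align}
\frac{\E[e^{-sQ}P_k(w)]}{\E[e^{-sQ}]}
\le(1+s)^k\,\Pi\big(\W,\sqrt{1+s}\,\eta^1,\sqrt{1+s}\,\eta^2\big)
\le(1+s)^k\,\Pi.
\end{align}
Equality holds at $s=0$. Comparing right derivatives there gives
$\E[QP_k(w)]\ge(\E[Q]-k)\Pi$. On the other hand,
$Q-w=\frac12\sk{\eta^1,G\eta^1}+\frac12\sk{\eta^2,G\eta^2}$ is a nonnegative
combination of entries of $G$. Hence \eqref{eq:negcorr} gives
$\E[(Q-w)P_k(w)]\le\E[Q-w]\,\Pi$. Subtracting proves the claim.
\end{proof}

\begin{corollary}[Negative moments]\label{co:moments}
Let $X$ be a probability vector on $V$. If $\sk{X,\E[G]X}\le1/(16k)$ under
$\nu^{\W,\eta}$, then
\begin{align}
\E\big[\sk{X,\psi}^{-k}\big]\le4(8k)^kP_k(1).
\end{align}
\end{corollary}
\begin{proof}
Take $\eta^1=8kX$ and $\eta^2=\eta$. By (P5), we can realize the Green's
function $G'$ of $\nu^{\W,\eta^1+\eta^2}$ so that $G'\le G$ entrywise. Then
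$w=\sk{\eta^1,G'\eta^2}\le8k\sk{X,\psi}$. Since $\E[G'(\eta^1+\eta^2)]=1$ by
\eqref{eq:ward}, we have
\begin{align}
m:=\E[w]=8k-64k^2\sk{X,\E[G']X}\ge4k.
\end{align}
Apply Lemma \ref{le:correlation} and distinguish $w\le m/2$ from $w>m/2$:
\begin{align}
\tfrac34m\,\E[P_k(w)]\le\E[wP_k(w)]\le\tfrac12m\,\E[P_k(w)]+mP_k(m/2).
\end{align}
Thus $\E[w^{-k}]\le\E[P_k(w)]\le4P_k(m/2)\le4P_k(1)$.
\end{proof}

\section{Localization beyond the Bethe threshold}\label{se:loc}

In this section, constants depend only on $b$. The moment of order $1/2$ is
exactly critical at $W_*$. To get past $W_*$, we let it oscillate slowly, as
is usual for fronts with a cutoff \cite{BD}. For $L\ge2$, define
\begin{align}
\phi(x)=\sqrt x\,\Big(2+\cos\frac{\log x}{L}\Big)\quad\text{for }x>0,
\qquad\phi(0)=0.
\end{align}
Then $\sqrt x\le\phi(x)\le3\sqrt x$ and $0\le x\phi'(x)/\phi(x)\le1$. Hence
$\phi$ is nondecreasing and $\phi(x)/x$ is nonincreasing. In particular,
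$\phi$ is subadditive.

\begin{lemma}[One step]\label{le:step}
There are $c_1,c_2>0$ such that for all sufficiently large $L$, all
$W\le W_*+c_1L^{-2}$, and all $x\ge0$,
\begin{align}\label{eq:step}
b\,\E[\phi(xW\tau_{W+x})]\le(1-c_2L^{-2})\,\phi(x)+3b\,e^{-L/2}.
\end{align}
\end{lemma}
\begin{proof}
By Jensen's inequality, the left-hand side is at most
$3b\sqrt{xW/(W+x)}$. This is at most $3be^{-L/2}$ if $x<e^{-L}$. If $x>e^L$
and $L$ is large, it is at most $3b\sqrt W\le\phi(x)/2$.

Now let $e^{-L}\le x\le e^L$, so that $\alpha:=\cos(L^{-1}\log x)\ge1/2$.
Replacing $\tau_{W+x}$ by $\tau_W$ increases the left-hand side. Put
\begin{align}
J=\sqrt{\frac W{2\pi}}\int_\R\Big(1-\cos\frac\xi L\Big)
e^{-W(\cosh\xi-1)}\,d\xi\ \ge0.
\end{align}
The density \eqref{eq:ig} multiplied by $e^{\xi/2}$ is even. Therefore
\begin{align}
b\,\E[\phi(xW\tau_W)]=bI(W)\phi(x)-b\alpha J\sqrt x
\le\big(bI(W)-\tfrac b6J\big)\phi(x).
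\end{align}
For $W\le W_*/2$, this suffices because $bI(W)\le bI(W_*/2)<1$. For
$W\in[W_*/2,W_*+1]$, restricting the integral to $|\xi|\le1$ gives
$bJ/6\ge2c_2L^{-2}$ with some $c_2>0$. We choose $c_1\le1$ so small that
$bI(W_*+c_1L^{-2})\le1+c_2L^{-2}$.
\end{proof}

Let $\zeta_V(x)$ denote the quantity \eqref{eq:zeta} for $\eta=\eta^V$.

\begin{lemma}\label{le:small}
There is $C_1$ such that for all sufficiently large $L$, all
$W\le W_*+c_1L^{-2}$, and all finite $V\supseteq B(x,\lceil C_1L^3\rceil)$,
\begin{align}\label{eq:small}
\E\big[\zeta_V(x)^{1/2}\big]\le e^{-L/3}.
\end{align}
\end{lemma}
\begin{proof}
For a self-avoiding path $\gamma=(x_0,\ldots,x_k)$ in $V$ with $x_0=x$, let
\begin{align}
\zeta(\gamma)=\eta^V_{x_k}
+\sum_{y\in V\setminus\gamma:\,y\sim x_k}W\,(G_{V\setminus\gamma}\eta^V)(y).
\end{align}
For $k=0$, this is $\zeta_V(x)$. Write $\gamma y$ for the path extended by $y$.
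Decomposing \eqref{eq:paths} at the last visit to $y$ gives
\begin{align}\label{eq:recursion}
\zeta(\gamma)=\eta^V_{x_k}+\sum_{y\in V\setminus\gamma:\,y\sim x_k}
W\,G_{V\setminus\gamma}(y,y)\,\zeta(\gamma y).
\end{align}
The variable $\zeta(\gamma y)$ depends only on $\beta_{V\setminus\gamma y}$.
We apply (P2) at $y$ to the marginal on $V\setminus\gamma$. Its boundary
vector is at least $\eta^V$ everywhere, and at least $\eta_y^V+W$ at $y$,
because $y\sim x_k$. Hence, given $\beta_{V\setminus\gamma y}$,
\begin{align}\label{eq:dominate}
G_{V\setminus\gamma}(y,y)\text{ is stochastically dominated by }
\tau_{W+\zeta(\gamma y)}.
\end{align}
In particular, each summand in \eqref{eq:recursion} has mean at most $W$, so
$\E[\zeta(\gamma)]\le(b+1)W$.

Let $a_j$ be the maximum of $\E[\phi(\zeta(\gamma))]$ over all paths with
$k\ge1$ and $B(x_k,j)\subseteq V$, with $a_j=0$ if there are none. Then
$a_0\le3\sqrt{(b+1)W}$. For $j\ge1$, such a path has $\eta^V_{x_k}=0$ and at
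most $b$ summands in \eqref{eq:recursion}. Subadditivity of $\phi$,
\eqref{eq:dominate}, and Lemma \ref{le:step} yield
\begin{align}\label{eq:aj}
a_j\le(1-c_2L^{-2})\,a_{j-1}+3b\,e^{-L/2}.
\end{align}
Note that no independence between the summands is used. It follows that
$a_j\le CL^2e^{-L/2}$ for $j\ge L^3/c_2$. For $k=0$, there are at most
$b+1\le2b$ summands. Thus, if $B(x,j)\subseteq V$, then
$\E[\phi(\zeta_V(x))]$ is at most twice the right-hand side of \eqref{eq:aj}.
This gives \eqref{eq:small} with $C_1=2/c_2$.
\end{proof}

The remaining step is a finite-volume fractional moment argument in the style
of \cite{ASFH}.

\begin{proof}[Proof of Theorem \ref{th:loc} -- Localization beyond $W_*$]
Let $B=B(x,n)$. By \eqref{eq:ward}, (P2), Lemma \ref{le:small}, and Jensen's
inequality,
\begin{align}\label{eq:psiB}
T(x)\ge\E[\zeta_B(x)^{-1}]\ge e^{2L/3},\qquad
\E[\psi_B(x)^{1/3}]\le\kappa\,\E[\zeta_B(x)^{1/3}]\le\kappa\,e^{-2L/9}.
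\end{align}
Now assume the volume bound. Let $B^+=B(x,n+1)$, $S=B^+\setminus B$, and
$V\supseteq B(x,n+2)$. Let $f\ge0$ be a deterministic function on $V$ which
vanishes on $B^+$, and put $u=G_Vf$ and $u'=G_{V\setminus B^+}f\le u$.
Decomposing paths at their first and last visit to $S$, we find
\begin{align}
u(x)\le\psi_B(x)\sum_{y,y'\in S}G_V(y,y')
\sum_{y''\notin B^+:\,y''\sim y'}W\,u'(y'').
\end{align}
Since $G_V(y,y')^2\le G_V(y,y)G_V(y',y')$, property (P2) gives
$\E[G_V(y,y')^{1/3}\,|\,\beta_{V\setminus S}]\le\kappa$. The variables
$\psi_B(x)$ and $u'$ are functions of $\beta_B$ and $\beta_{V\setminus B^+}$,
respectively, and these are independent by (P1). Using $|S|^2\le e^{L/5}$ and
\eqref{eq:psiB}, we obtain
\begin{align}\label{eq:contract}
\E[u(x)^{1/3}]&\le\kappa^2(b+1)W^{1/3}e^{L/5-2L/9}
\max_{\dist(x,y'')=n+2}\E[u(y'')^{1/3}]\nonumber\\
&\le\frac12\max_{\dist(x,y'')=n+2}\E[u(y'')^{1/3}]
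\end{align}
if $L_1$ is large enough.

To prove \eqref{eq:decay}, we may enlarge $V$ as much as we like. We iterate
\eqref{eq:contract} with $f=1_{\{z\}}$ and finish with the bound
$\E[G_V(\cdot,z)^{1/3}]\le\kappa$. Iterating with $f=\eta^V$ instead, and
finishing with $\E[\psi_V^{1/3}]\le1$, shows that $\E[\psi_V(x)^{1/3}]\to0$
as $V$ exhausts $\G$. Hence the martingale limit vanishes, and the VRJP is
recurrent.
\end{proof}

\section{Removing the killing}\label{se:criterion}

From now on, $\G$ is an $M$-layer lattice over $\Z^d$ with $d\ge3$, and
$W\in[W_*,W_*+1]$ unless stated otherwise. Constants $C$ depend only on $d$.

Every finitely supported function $f$ on $\G$ satisfies
\begin{align}\label{eq:sobolev}
\|f\|_6^2\le C\sum_{\{i,j\}:\,i\sim j}(f_i-f_j)^2.
\end{align}
Indeed, let $F(z)$ be the $\ell^2$ norm of $f$ on the vertices over
$z\in\Z^d$. Then $\|f\|_6\le\|F\|_6\le\|F\|_{2d/(d-2)}$. By the triangle
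inequality, the Dirichlet energy of $F$ is at most that of $f$. So
\eqref{eq:sobolev} follows from the Sobolev inequality on $\Z^d$.

The next lemma is deterministic. Its proof is a level set argument of
De~Giorgi--Stampacchia type.

\begin{lemma}[Effect of a small mass]\label{le:mass}
Let $V$ be finite, $H>0$, $\eta\ge\eta^V$, and $\psi=G\eta$, extended by $1$
outside $V$. For $x\in V$, put
\begin{align}
Z=\sup_y\ \max(\psi_y,\psi_y^{-1})\,(1+\dist(x,y))^{-1/12}\ \ge1.
\end{align}
Then $G(x,x)-(H+t)^{-1}(x,x)\le CZ^{22}t^{1/8}$ for all $t>0$.
\end{lemma}
\begin{proof}
For $f$ supported in $V$, the equation $H\psi=\eta$ gives
\begin{align}\label{eq:energy}
\cE(f,f):=\sk{\psi f,H\psi f}
&=\sum_{\{i,j\}\subseteq V:\,i\sim j}W\psi_i\psi_j(f_i-f_j)^2
+\sum_{i\in V}\eta_i\psi_if_i^2\nonumber\\
&\ge\sum_{\{i,j\}:\,i\sim j}W\psi_i\psi_j(f_i-f_j)^2.
\end{align}
Let $q(y)=G(x,y)/(\psi_x\psi_y)$ on $V$ and $q=0$ elsewhere. Then
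$\cE(q,f)=f(x)$. For $s>0$, let $U_s=\{q>s\}$ and $v(s)=|U_s|$. Every
component $U$ of $U_s$ contains $x$, since $f=(q-s)1_U$ satisfies
$\cE(q,f)>0$. Hence $1+\dist(x,y)\le v(s)$ on $U_s$, and every edge $\{i,j\}$
touching $U_s$ has $\psi_i\psi_j\ge Z^{-2}(2v(s))^{-1/6}$.

Take $f=\min((q-s)_+,s)$. This is a nondecreasing $1$-Lipschitz function of
$q$ which vanishes at $0$, so $\cE(f,f)\le\cE(q,f)\le s$. By
\eqref{eq:sobolev} and \eqref{eq:energy},
\begin{align}
s^2v(2s)^{1/3}\le CZ^2v(s)^{1/6}s,\quad\text{and hence}\quad
(2s)^6v(2s)\le CZ^6\big(s^6v(s)\big)^{1/2}.
\end{align}
The supremum of $s^6v(s)$ over $s>0$ is finite, because $V$ is finite. It
follows that
\begin{align}\label{eq:levels}
v(s)\le CZ^{12}s^{-6},\qquad\max q\le CZ^2.
\end{align}

Write $G^t=(H+t)^{-1}$ and $\mu(y)=tG^t(x,y)\psi_y/\psi_x$. Since
$(H+t)\psi\ge t\psi$, we have $\sum_y\mu(y)\le1$. Since $G^t\le G$ entrywise,
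we have $\mu(y)\le t\psi_y^2q(y)$. The identity $G-G^t=tG^tG$ and
\eqref{eq:levels} now give
\begin{align}
\frac{G(x,x)-G^t(x,x)}{\psi_x^2}=\sum_y\mu(y)q(y)
&\le s+t\sum_{y\in U_s}\psi_y^2q(y)^2\nonumber\\
&\le s+CtZ^6v(s)^{7/6}\le s+CtZ^{20}s^{-7}.
\end{align}
We choose $s=t^{1/8}$ and use $\psi_x\le Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:criterion} -- Criterion for transience]
Fix a finite connected set $V$. For $h\in[0,h_0]$, define
\begin{align}
\Delta(h)=\max_{x\in V}\big(\bar G_{V,h}(x,x)-\bar G_{V,h_0}(x,x)\big).
\end{align}
By \eqref{eq:bhs}, $\Delta$ is continuous, and $\Delta(h_0)=0$. We will show
that
\begin{align}\label{eq:bootstrap}
\Delta(h)\le\frac1{64p}\quad\Longrightarrow\quad\Delta(h)\le\frac1{128p}.
\end{align}
Then $\Delta(0)\le1$, and the theorem follows by letting $V$ exhaust $\G$ and
applying Lemma \ref{le:transient}.

Assume the left-hand side of \eqref{eq:bootstrap}. We work under
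$\nu^{\W,\eta^V+h}$ and extend $\psi$ by $1$ outside $V$. By (P5), the
operator for $h_0$ can be realized as $H+D$, where $D\ge0$ is diagonal,
independent of $H$, and has mean $h_0-h$. Constants $C_p$ and $K_1$ depend
only on $d$ and $p$.

\emph{Step 1: Moments of $\psi$.} We claim that
\begin{align}\label{eq:psimoments}
\E[\psi_x^{-p}]+\E[\psi_x^p]\le C_pK_1^{rp}\quad\text{for all }x.
\end{align}
By \eqref{eq:ward}, $\E[\psi_x^p]\le1+\E[\psi_x^{-p}]$, so it suffices to
treat the negative moment for $x\in V$. The equation $H\psi=\eta^V+h$ gives
$\beta_z\psi_z\ge W\psi_{z'}$ for $z\in V$ and $z'\sim z$. Consider a geodesic
$x=z_0,\ldots,z_m=y$ with $m\le r$ and $z_0,\ldots,z_{m-1}\in V$. Then
\begin{align}\label{eq:harnack}
\psi_y\le\Xi_y\psi_x,\qquad\Xi_y=\prod_{i<m}\frac{\beta_{z_i}}W.
\end{align}
By (P1), the factors with even index are independent, and so are those with
odd index. By \eqref{eq:laplace}, their $L^{4p}$ norms are bounded by some
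$K_1\ge1$. The Cauchy--Schwarz inequality gives $\|\Xi_y\|_{2p}\le K_1^r$.

If $B(x,r)\not\subseteq V$, we apply \eqref{eq:harnack} to a nearest
$y\notin V$ and obtain \eqref{eq:psimoments}. Otherwise, note that
$\bar G_{V,h}-\bar G_{V,h_0}=\E[H^{-1}-(H+D)^{-1}]$ is positive semidefinite.
Hence all its entries are at most $\Delta(h)$, and \eqref{eq:cond2} gives
$\sk{X_x,\bar G_{V,h}X_x}\le1/(32p)$. Corollary \ref{co:moments} with $k=2p$
shows that $\|\sk{X_x,\psi}^{-1}\|_{2p}\le C_p$. By \eqref{eq:harnack},
\begin{align}
\psi_x^{-1}\le\sk{X_x,\psi}^{-1}\sum_yX_x(y)\,\Xi_y,
\end{align}
and \eqref{eq:psimoments} follows from the Cauchy--Schwarz inequality.

\emph{Step 2: The increment.} Let $x\in V$, and let $Z$ be as in Lemma
\ref{le:mass}. By \eqref{eq:psimoments}, \eqref{eq:volume}, and
$p\ge12(d+2)$,
\begin{align}
\E[Z^p]\le C_pK_1^{rp}\sum_{n\ge0}M(2n+1)^d(1+n)^{-p/12}\le C_pK_1^{rp}M.
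\end{align}
The map $D\mapsto(H+D)^{-1}(x,x)$ is convex and decreasing. Jensen's
inequality therefore gives $\E[(H+D)^{-1}(x,x)\,|\,H]\ge(H+h_0)^{-1}(x,x)$.
By Lemma \ref{le:mass} and $p\ge22$,
\begin{align}
\bar G_{V,h}(x,x)-\bar G_{V,h_0}(x,x)\le Ch_0^{1/8}\E[Z^{22}]
\le C_pK_1^{22r}M^{22/p}h_0^{1/8}.
\end{align}
We may assume $C_p\ge1$. With $K=128pC_pK_1^{22}$, condition \eqref{eq:cond1}
yields \eqref{eq:bootstrap}.
\end{proof}

\section{Comparison with the tree}\label{se:tree}

\subsection{Two estimates}

Objects on the $2d$-regular tree carry a superscript $\T$. Theorem 1.2 of
\cite{PW} states that on the rooted tree with branching number $b$, the
expected total time spent at the root is at most $e^{C_0/\sqrt\eps}$ for
$W=W_*+\eps$ and $0<\eps\le\eps_0$. Here $C_0$ and $\eps_0\le1$ depend only
on $b$. Adding edges does not increase this quantity, so
\begin{align}\label{eq:PW}
\bar G_0^{\T}(o,o)\le e^{C_0/\sqrt\eps}\qquad\text{for }0<\eps\le\eps_0
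\text{ and all }o\in\T.
\end{align}
Let $P$ be the transition operator of simple random walk on $\T$. Its norm on
$\ell^2(\T)$ is $\rho=2\sqrt b/(b+1)<1$.

\begin{lemma}\label{le:smear}
For $h>0$ and $X=P^r1_{\{o\}}$, one has
$\sk{X,\bar G_h^{\T}X}\le\rho^{2r}\,\bar G_0^{\T}(o,o)$.
\end{lemma}
\begin{proof}
The kernel $\bar G_h^{\T}$ is positive semidefinite and has row sums $1/h$.
Thus it is a bounded positive operator. Like $P$, it depends only on the
distance. The product $P\bar G_h^{\T}$ then also depends only on the distance
and is symmetric, so the two operators commute. Hence
\begin{align}
\sk{X,\bar G_h^{\T}X}=\big\|P^r(\bar G_h^{\T})^{1/2}1_{\{o\}}\big\|_2^2
\le\rho^{2r}\,\bar G_h^{\T}(o,o)\le\rho^{2r}\,\bar G_0^{\T}(o,o).
\end{align}
\end{proof}

Let $g$ be the girth of $\G$, and let $\pi:\T\to\G$ be a covering map.
Distinct vertices with the same image are at distance at least $g$. The
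killed VRJP may travel much further than $g$, but by symmetry it is unlikely
to close a cycle.

\begin{lemma}[Locality]\label{le:local}
For $h\in(0,1]$ and $y,z\in\T$ with $\dist(y,z)\le g/2$,
\begin{align}
\bar G_h(\pi y,\pi z)\le\bar G_h^{\T}(y,z)+Ch^{-3}b^{-g/2}.
\end{align}
\end{lemma}
\begin{proof}
Root $\T$ at $y$, and let $\sigma$ be a Haar distributed automorphism fixing
$y$. We first show that
\begin{align}
\PP(\pi\sigma u=\pi\sigma v)&\le b^{1-g/2}&&\text{for }u\ne v,\label{eq:coll1}\\
\PP(\pi\sigma u=\pi z)&\le b^{1-g/2}&&\text{for }\dist(y,u)\ge g/2.\label{eq:coll2}
\end{align}
In \eqref{eq:coll1}, we may assume $\dist(u,v)\ge g$, and then that $u$ is at
distance at least $g/2$ from the last common ancestor of $u$ and $v$. In both
cases, let $u'$ be the ancestor of $u$ at distance $m=\lceil g/2\rceil-1$.
Condition on the restriction of $\sigma$ to the complement of the strict
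descendants of $u'$. In the first case, this fixes $\sigma v$. The vertex
$\sigma u$ is then uniform among the $b^m$ descendants of $\sigma u'$ at
distance $m$. Since $2m<g$, the map $\pi$ is injective on them. This proves
both bounds.

Let $\tilde Y$ be the VRJP on $\T$ started at $y$. Let $R_t$ consist of the
vertices visited up to time $t$ and their neighbors. Jumps to unvisited
vertices occur at total rate at most $2dW$, so $\E[|R_t|^2]\le C(1+t)^2$.
The law of $\tilde Y$ is invariant under $\sigma$. By \eqref{eq:coll1}, $\pi$
therefore fails to be injective on $R_t$ with probability at most
$C(1+t)^2b^{-g/2}$. As long as it is injective, $\pi\tilde Y$ has the jump
rates of the VRJP on $\G$, and the two processes can be coupled to agree.

If $\pi\tilde Y_t=\pi z$ but $\tilde Y_t\ne z$, then
$\dist(y,\tilde Y_t)\ge g/2$. By \eqref{eq:coll2}, this event has probability
at most $b^{1-g/2}$. Altogether,
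\begin{align}
\PP_{\pi y}(Y_t=\pi z)\le\PP(\tilde Y_t=z)+C(1+t)^2b^{-g/2}.
\end{align}
We multiply by $e^{-ht}$ and integrate.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{th:main} -- Shift of the critical point]
For part (a), take $L=20\log M$ in Theorem \ref{th:loc}. For large $M$,
\eqref{eq:volume} gives $|B(x,n+1)|\le M(2n+3)^d\le M^2=e^{L/10}$, and the
claim follows. The lower bound in \eqref{eq:bethe-law} is the first assertion
of Theorem \ref{th:loc} with $L=\sqrt{c_1/\eps}$.

For the rest of part (b), we verify the hypotheses of Theorem
\ref{th:criterion}. Since $M\le e^{g/a}$, we can fix
$p=p(d,a)\ge12(d+2)$ such that $M^{22/p}\le b^{g/128}$. With $K=K(d,p)$, set
\begin{align}
h_0=b^{-g/8},\qquad r=\lfloor\delta g\rfloor,\qquad
\delta=\min\Big(\frac14,\frac{\log b}{128\log K}\Big).
\end{align}
Then $K^r\le b^{g/128}$ and $h_0^{1/8}=b^{-g/64}$, so \eqref{eq:cond1} holds.
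Both $g$ and $r$ are large when $M$ is large.

Let $\eps\le\eps_0$. For a vertex $x=\pi o$ of $\G$, let $X_x$ be the image
of the probability vector $P^r1_{\{o\}}$ under $\pi$. Any two points of
$B(o,r)$ are at distance at most $g/2$. Lemmas \ref{le:smear} and
\ref{le:local} and the bound \eqref{eq:PW} give
\begin{align}
\sk{X_x,\bar G_{h_0}X_x}\le\rho^{2r}e^{C_0/\sqrt\eps}+Cb^{-g/8}.
\end{align}
The first term is at most $\rho^r$ if $\sqrt\eps\ge C_0/(r\log(1/\rho))$.
Since $r\ge\frac12\delta a\log M$, this holds whenever
$\eps\ge C'(\log M)^{-2}$, for a suitable $C'=C'(d,a)$. For large $M$,
condition \eqref{eq:cond2} is then satisfied. By Theorem \ref{th:criterion}
and Lemma \ref{le:local},
\begin{align}
T(x)\le\bar G_{h_0}(x,x)+1\le e^{C_0/\sqrt\eps}+2.
\end{align}
This is the upper bound in \eqref{eq:bethe-law}, after enlarging the
constant. Finally, $T(x)$ is nonincreasing in $W$, so it is finite for all
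$\eps\ge C'(\log M)^{-2}$. Lemma \ref{le:transient} gives transience.
\end{proof}

\begin{thebibliography}{BGRT23}

\bibitem[AAL$^+$17]{AAL}
A.~Altieri, M.C. Angelini, C.~Lucibello, G.~Parisi, F.~Ricci-Tersenghi, and
T.~Rizzo.
\newblock Loop expansion around the Bethe approximation through the $M$-layer
construction.
\newblock {\em J. Stat. Mech.}, 113303, 2017.

\bibitem[ASFH01]{ASFH}
M.~Aizenman, J.H. Schenker, R.M. Friedrich, and D.~Hundertmark.
\newblock Finite-volume fractional-moment criteria for Anderson localization.
\newblock {\em Comm. Math. Phys.}, 224:219--253, 2001.

\bibitem[BD97]{BD}
\'E.~Brunet and B.~Derrida.
\newblock Shift in the velocity of a front due to a cutoff.
\newblock {\em Phys. Rev. E}, 56:2597--2604, 1997.

\bibitem[BGRT23]{BGRT}
M.~Baroni, G.~Garcia Lorenzana, T.~Rizzo, and M.~Tarzia.
\newblock Corrections to the Bethe lattice solution of Anderson localization.
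\newblock arXiv:2304.10365, 2023.

\bibitem[BHS19]{BHS}
R.~Bauerschmidt, T.~Helmuth, and A.~Swan.
\newblock Dynkin isomorphism and Mermin--Wagner theorems for hyperbolic sigma
models and recurrence of the two-dimensional vertex-reinforced jump process.
\newblock {\em Ann. Probab.}, 47:3375--3396, 2019.

\bibitem[BS12]{BS}
A.-L. Basdevant and A.~Singh.
\newblock Continuous-time vertex reinforced jump processes on Galton--Watson
trees.
\newblock {\em Ann. Appl. Probab.}, 22:1728--1743, 2012.

\bibitem[CZ21]{CZ}
A.~Collevecchio and X.~Zeng.
\newblock A note on recurrence of the vertex reinforced jump process and
fractional moments localization.
\newblock {\em Electron. J. Probab.}, 26, 2021. arXiv:1804.02739.

\bibitem[DMR17]{DMR}
M.~Disertori, F.~Merkl, and S.W.W. Rolles.
\newblock A supersymmetric approach to martingales related to the
vertex-reinforced jump process.
\newblock {\em ALEA Lat. Am. J. Probab. Math. Stat.}, 14:529--555, 2017.

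\bibitem[DS10]{DS}
M.~Disertori and T.~Spencer.
\newblock Anderson localization for a supersymmetric sigma model.
\newblock {\em Comm. Math. Phys.}, 300:659--671, 2010.

\bibitem[DSZ10]{DSZ}
M.~Disertori, T.~Spencer, and M.R. Zirnbauer.
\newblock Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model.
\newblock {\em Comm. Math. Phys.}, 300:435--486, 2010.

\bibitem[ES63]{ES}
P.~Erd\H{o}s and H.~Sachs.
\newblock Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl.
\newblock {\em Wiss. Z. Univ. Halle, Math.-Nat.}, 12:251--257, 1963.

\bibitem[LW20]{LW}
G.~Letac and J.~Weso{\l}owski.
\newblock Multivariate reciprocal inverse Gaussian distributions from the
Sabot--Tarr\`es--Zeng integral.
\newblock {\em J. Multivariate Anal.}, 175:104559, 2020.

\bibitem[MF94]{MF}
A.D. Mirlin and Y.V. Fyodorov.
\newblock Distribution of local densities of states, order parameter function,
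and critical behavior near the Anderson transition.
\newblock {\em Phys. Rev. Lett.}, 72:526--529, 1994.

\bibitem[Pou24]{P}
R.~Poudevigne-Auboiron.
\newblock Monotonicity and phase transition for the VRJP and the ERRW.
\newblock {\em J. Eur. Math. Soc.}, 26, 2024. arXiv:1911.02181.

\bibitem[PW24]{PW}
R.~Poudevigne-Auboiron and P.~Wildemann.
\newblock $\mathbb H^{2|2}$-model and vertex-reinforced jump process on regular
trees: infinite-order transition and an intermediate phase.
\newblock {\em Comm. Math. Phys.}, 405, 2024. arXiv:2309.01221.

\bibitem[ST15]{ST}
C.~Sabot and P.~Tarr\`es.
\newblock Edge-reinforced random walk, vertex-reinforced jump process and the
supersymmetric hyperbolic sigma model.
\newblock {\em J. Eur. Math. Soc.}, 17:2353--2378, 2015.

\bibitem[STZ17]{STZ}
C.~Sabot, P.~Tarr\`es, and X.~Zeng.
\newblock The vertex reinforced jump process and a random Schr\"odinger
operator on finite graphs.
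\newblock {\em Ann. Probab.}, 45:3967--3986, 2017.

\bibitem[SZ19]{SZ}
C.~Sabot and X.~Zeng.
\newblock A random Schr\"odinger operator associated with the vertex reinforced
jump process on infinite graphs.
\newblock {\em J. Amer. Math. Soc.}, 32:311--349, 2019.

\bibitem[Zir91]{Z}
M.R. Zirnbauer.
\newblock Fourier analysis on a hyperbolic supermanifold with constant
curvature.
\newblock {\em Comm. Math. Phys.}, 141:503--522, 1991.

\end{thebibliography}
\end{document}
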